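\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\su}{\mathsf u}
\newcommand{\sr}{\mathsf r}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nz}[1]{[\![#1]\!]}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} \emph{#2}}

\title{Derivation of the kinetic wave equation on general domains}
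\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a system of four cubic Schr\"odinger equations coupled by four-wave mixing, with a smooth frequency cut-off in the nonlinearity and random high frequency data. We derive the kinetic wave equation, for as long as its solution stays bounded, in two regimes. When the kinetic time is the time needed to cross the domain, the result holds for the Laplacian of every closed manifold of dimension $d\geq3$, and the limit contains transport by the geodesic flow. For much longer kinetic times, including $T_{kin}\gg1$, it holds on every smooth compact domain of dimension $d\geq2$ for a generic lower order perturbation of the eigenvalues, and the limit does not depend on the domain. No assumption is made on the geodesic flow or on the eigenfunctions. The proof replaces lattice point counting by operator bounds for Feynman graphs, and shows that a renormalised Dyson series converges geometrically on the whole time interval.
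\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{From four-wave mixing to the kinetic wave equation}
Let $M$ be a smooth compact Riemannian manifold of dimension $d\geq2$. It may have a smooth boundary, on which the Dirichlet condition is imposed. Fix a real orthonormal basis of eigenfunctions, $-\Delta e_n=\mu_n^2e_n$. We study the kinetic limit of
\begin{equation}\tag{NLS}\label{NLS}
i\sigma_j\partial_tu_j=H_ju_j+\lambda^2\chi\Big(\prod_{l\neq j}\overline{\chi u_l}\Big),\qquad j=1,\dots,4,\qquad \sigma=(+,-,+,-).
\end{equation}
Here $\chi$ stands for $\chi(\ep\sqrt{-\Delta})$, with $\chi\in C_c^\infty((0,\infty))$ an arbitrary real function. The operator $H_j$ is $-|b_j|\Delta$, or a lower order perturbation of it, where $b_j$ has the sign $\sigma_j$ and
\begin{equation}\label{galilei}
\frac1{b_1}+\frac1{b_2}+\frac1{b_3}+\frac1{b_4}=0 .
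\end{equation}
This is the usual mass resonance condition. If $u_2,u_4$ are replaced by their conjugates, the nonlinearity of the first equation reads $u_2\overline{u_3}u_4$ up to cut-offs. Thus \eqref{NLS} is the four-component version of the cubic Schr\"odinger equation, without self- or cross-phase modulation. It has the Hamiltonian $\sum_j\langle H_ju_j,u_j\rangle+2\lambda^2\operatorname{Re}\int\prod_j\chi u_j$. It conserves $\sum_j\|u_j\|_{L^2}^2$, so its solutions are global.

The data are the Gaussian fields
\begin{equation}\label{data}
u_j(0)=\ep^{d/2}\sum_nG_{j,n}\Op(A_j)e_n,
\end{equation}
where the $G_{j,n}$ are independent standard complex Gaussians and $A_j\in C_c^\infty(T^*M)$. We write $\Op$ for a semiclassical quantisation with parameter $\ep$, compressed to $\cH=\operatorname{span}\{e_n:\ep\mu_n\leq R\}$. The constant $R$ is such that $\chi$ and the $A_j$ vanish for $|\xi|\geq R-1$.

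The expected limit, on the time scale $T_{kin}=\ep^{-2}\lambda^{-4}$, is the kinetic wave equation on $T^*M$
\begin{equation}\tag{KWE}\label{KWE}
\partial_sf_j+\Lambda b_j\{|\xi|^2,f_j\}=\mathcal C_j[f],\qquad f_j(0)=|A_j|^2 .
\end{equation}
Here $\Lambda\geq0$ is a constant, $\{|\xi|^2,\cdot\}$ generates the geodesic flow, and, with $\Omega=\sum_ib_i|\xi_i|^2$,
$$
\mathcal C_j[f](x,\xi_j)=(2\pi)^{1-2d}\int_{(T_x^*M)^3}\delta\Big(\sum_i\xi_i\Big)\delta(\Omega)\prod_i\chi(|\xi_i|)^2\Big[\sum_{i=1}^4\sigma_i\sigma_j\prod_{l\neq i}f_l(x,\xi_l)\Big]\prod_{i\neq j}d\xi_i .
$$
We shall say that \emph{the kinetic limit holds on $[0,\tau]$} if there are $c,C>0$ such that, for small $\ep$ and all $j$,
\begin{equation}\label{limit}
\sup_{0\leq s\leq\tau}\big\|\ep^{-d}\,\E\big[u_j\otimes\overline{u_j}\big](sT_{kin})-\Op(f_j(s))\big\|_{L^2\to L^2}\leq C\ep^c .
\end{equation}

\subsection{Background}
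We refer to \cite{Naz} for the physics of wave turbulence.

\subsubsection{Flat tori}
For the scalar cubic equation, the onset of the kinetic regime was established in \cite{BGHS}. The kinetic time was approached up to a small power in \cite{CG1,DH1}. Deng and Hani then derived the kinetic equation in dimension $d\geq3$ for power laws $\ep^2\ll T_{kin}\lesssim1$ \cite{DH2,DH3}, and reached the full lifespan of its solution in \cite{DH4}. Collot and Germain \cite{CG2} studied the regime $T_{kin}\gg1$. They showed that terms of the Dyson series grow too fast on the standard torus, and that generic quadratic dispersion relations allow one to go almost up to $T_{kin}$.

\subsubsection{Other geometries}
The paper \cite{CG2} asks whether the kinetic equation holds for generic dispersion relations when $T_{kin}\gg1$, and what happens on more general domains. These questions are our starting point. Germain and Zhu \cite{GZ} argued heuristically, from Berry's random wave conjecture, that chaotic domains lead to a universal radial kinetic equation. A model whose linear part is a random matrix was treated below the kinetic time in \cite{DGH}. To our knowledge, no kinetic wave equation had been derived on a curved manifold or on a general bounded domain.

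\subsubsection{Inhomogeneous problems}
In flat space, kinetic equations with transport were obtained below the kinetic time for quadratic equations \cite{ACG}. The kinetic time was reached in the presence of a time dependent noise \cite{HRST}, and for a nonlinearity given by a Wick product \cite{HSZ}.

\subsection{Convergence for $T_{kin}\sim\ep$ and the Laplacian}
Waves of frequency $\ep^{-1}$ cross $M$ in a time of order $\ep$. For this kinetic time, both the collisions and the global geometry appear in the limit.

\begin{theorem}\label{thA}
Let $M$ be a closed manifold of dimension $d\geq3$. Let $H_j=-|b_j|\Delta$, where the $|b_j|$ are distinct and \eqref{galilei} holds, and let $T_{kin}=\Lambda\ep$ for any $\Lambda>0$. If \eqref{KWE} has a bounded solution on $[0,\tau]$, then the kinetic limit \eqref{limit} holds on $[0,\tau]$.
\end{theorem}

Neither $\tau$ nor $\Lambda$ is assumed small, and conjugate points are allowed.

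\subsection{Convergence for $T_{kin}\gg1$ and generic dispersion relations}
For longer times we perturb the eigenvalues, and keep the eigenfunctions of $M$. Take $b_j=\sigma_j$ and
\begin{equation}\label{generic}
H_je_n=\big(\mu_n^2+\zeta_{j,n}\,\mu_n^{2-\kappa}\big)e_n .
\end{equation}
Genericity refers to the measure for which the $\zeta_{j,n}$ are independent, with a common density in $C_c^\infty(\R)$. The $H_j$ depend neither on $\ep$ nor on time, and $\E$ in \eqref{limit} only averages over the data. In this setting all symbols are functions of $|\xi|$ alone, $\Op(a)=a(\ep\sqrt{-\Delta})$, and $\Lambda=0$.

\begin{theorem}\label{thB}
Let $d\geq2$, let $M$ be with or without boundary, and let $T_{kin}=\ep^{-\nu}$ with $-2<\nu<\frac23$. Assume one of the following:
\begin{itemize}
\item[(i)] $\kappa>0$ is small enough, depending on $d$ and $\nu$;
\item[(ii)] $M$ is closed, $d\geq3$, and $0<\kappa<\min(1,1+\frac\nu2)$.
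\end{itemize}
Let $A_j=A_j(|\xi|)$, and suppose that \eqref{KWE} has a bounded solution on $[0,\tau]$. Then \eqref{limit} holds for $\zeta$ outside a set of measure $O(\ep^\infty)$. In particular, for almost every $\zeta$ and all large enough integers $\ep^{-1}$,
$$
\sup_{0\leq s\leq\tau}\ \sup_{j,n}\Big|\ep^{-d}\,\E|\langle u_j(sT_{kin}),e_n\rangle|^2-f_j(s,\ep\mu_n)\Big|\leq C\ep^c .
$$
\end{theorem}

If the $A_j$ are equal, then so are the $f_j$. They solve the kinetic equation of \cite{CG2}, with the cut-off in the kernel and time rescaled by $2$. The limit is the same for all domains, which is the kind of universality predicted in \cite{GZ}. On a closed manifold of dimension $d\geq3$ and for $\nu\geq0$, a perturbation of any order in $(1,2)$ suffices.

\begin{remark}
For $d\geq3$, Theorem~\ref{thB} applies with \emph{every} $\tau>0$. Indeed, the angular integral of $\delta(\sum\xi_i)$ is the integral over $\R^d$ of four Fourier transforms of spherical measures. Each is $O(\langle x\rangle^{(1-d)/2})$ for radii in the support of $\chi$, so this integral is bounded. Hence $\|\mathcal C[f]\|_\infty\lesssim\|f\|_1^2\|f\|_\infty$ for radial $f$. Since $f\geq0$ and $\sum_j\int f_j$ is conserved, the solution is global.
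\end{remark}

\subsection{Ideas of the proof}
There is no exact conservation of momentum on $M$, so graphs cannot be estimated by counting. We regard a vertex as a tensor with four legs, and a graph as a composition of operators. A vertex used with one input and three outputs, or conversely, has norm about $1$. With two inputs and two outputs it gains a power of $\ep$. Section~\ref{sec:skeleton} shows that, once ladders are set aside, a skeleton graph gains a power of $\ep$ proportional to its size.

To reach long times we add a counterterm, which turns the leading graphs into the Wild expansion of \eqref{KWE}. This expansion has nonnegative terms, so it converges on the whole lifespan and no induction on time is needed. The stability of the approximate solution then follows from the symplectic structure. Apart from local facts, the geometry only enters through Lemma~\ref{lem:geometry}, which says that waves that have collided rarely meet again.

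Several tools are borrowed. Partition norms of tensors are used as in \cite{DNY}. The role of leading graphs and ladders is known from \cite{LS,DH2,DH3}, and our graphs are close to the molecules of Deng and Hani, who also remove vertices one by one. They are the coloured graphs of \cite{GS}, where melons and chains are likewise singled out. The formalism with response fields is that of \cite{MSR}. Expansions around a damped propagator appear in \cite{ESY}, and Wild sums in \cite{Wild}.

\subsection{The scalar equation}
Our theorems answer the questions of \cite{CG2} for the system \eqref{NLS}, but not for the scalar equation, and we do not remove the cut-off. For the nonlinearity $|u|^2u$, the local density acts as a potential well before the kinetic time. On a general domain it cannot be removed by a phase, and the bound \eqref{vertex} below fails in general.

\medskip\noindent\underline{Open question} Do Theorems~\ref{thA} and~\ref{thB} hold for the nonlinearity $|u|^2u$?

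\subsection{Notations}
We set $L=\log(1/\ep)$, and write $X\prec Y$ for $X\leq CL^CY$. The constants $c,C>0$ do not depend on $\ep$ and may change from line to line. The Schatten classes are denoted by $S_p$, and $N=\dim\cH\lesssim\ep^{-d}$. The index $j$ is called the \emph{colour}. We use freely the semiclassical calculus and Egorov's theorem for bounded times \cite{Zw}.

\section{Graph analysis}\label{sec:graphs}

\subsection{Rescaling}
We dilate $M$ by $\ep^{-1}$, and keep the names $e_n$, $\Delta$, $H_j$ on the dilated manifold $M_\ep$. Thus $e_n$ is normalised in $L^2(M_\ep)$, and $H_j$ is multiplied by $\ep^2$. Set
$$
T=\ep^{-2}T_{kin},\qquad U_j(s)=e^{-i\sigma_jTsH_j},\qquad \Theta(s)(v_1,\dots,v_4)=\sqrt T\int_{M_\ep}\prod_j\chi U_j(s)v_j .
$$
We identify $\Theta(s)$ with its tensor in the basis $(e_n)$. The profiles $v_j(s)=U_j(-s)u_j(sT_{kin})\in\cH$ solve
\begin{equation}\label{profile}
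\partial_sv_j=\mathcal N_j(v):=-i\sigma_j\,\overline{\Theta(s)(v_1,\dots,v_{j-1},\,\cdot\,,v_{j+1},\dots,v_4)} .
\end{equation}
They have independent Gaussian data, with covariances $C_j=\Op(f_j(0))+O(\ep)$. Let $\Phi_j^s$ be the Hamiltonian flow of $\Lambda b_j|\xi|^2$, which is the identity in Theorem~\ref{thB}. Then $U_j(s)^*\Op(a)U_j(s)=\Op(a\circ\Phi^s_j)+O(\ep)$. Our aim is therefore
\begin{equation}\label{goal}
\E\,v_j(s)v_j(s)^*=\Op(f_j(s)\circ\Phi_j^s)+O(\ep^c).
\end{equation}

The approximate solution is built on a very fine grid $\I=\{0,\eta,2\eta,\dots,\tau\}$, with $\eta\sim e^{-L^2}$. On the grid, $\int ds$ means $\eta\sum_s$, the derivative is the forward difference quotient, and $\delta(s-s')=\eta^{-1}\one_{s=s'}$. Since $\Theta$ is Lipschitz with constant $\ep^{-C}$, sums and integrals involving a bounded number of vertices agree up to $O(\ep^\infty)$.

\subsection{Wild expansion, renormalised Dyson series}
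For smooth symbols $a=(a_i)_{i\neq j}$ and $\ell\in\R$, let
$$
q_j^\ell[a](x,\xi_j)=(2\pi)^{-2d}\int\delta\Big(\sum_i\xi_i\Big)e^{i\ell\Omega}\prod_i\chi(|\xi_i|)^2\prod_{i\neq j}a_i(x,\xi_i)\,d\xi_i .
$$
Write $\xi_i=p_i+b_j\xi_j/b_i$. By \eqref{galilei}, the constraint becomes $\sum_{i\neq j}p_i=0$, and $\Omega=\sum_{i\neq j}b_i|p_i|^2$. This is a nondegenerate quadratic form on $\R^{2d}$, independent of $\xi_j$. By stationary phase,
\begin{equation}\label{qdecay}
\|q_j^\ell[a]\|_{C^k}\lesssim\langle\ell\rangle^{-d}\prod_i\|a_i\|_{C^{k+C}} .
\end{equation}
Let $a^{(i)}$ be $a$ with $a_i$ replaced by $1$, and set
$$
Q_j[a]=\int_\R q_j^\ell[a]\,d\ell,\qquad\Gamma_j[a]=\sum_{i\neq j}\sigma_i\sigma_j\int_0^\infty q_j^\ell[a^{(i)}]\,d\ell .
$$
Then $\mathcal C_j[f]=Q_j[f]+2\operatorname{Re}\Gamma_j[f]\,f_j$. In the variables $p$, both $Q$ and $\operatorname{Re}\Gamma$ are integrals against the fixed locally finite measure $\delta(\Omega)dp$. They are thus bounded in the uniform norm and obey Leibniz's rule. By Gr\"onwall's lemma, the bounded solution $f$ is smooth.

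\begin{lemma}\label{lem:wild}
There is $c>0$ such that, for complex $|w|\leq1+c$, the problem
$$
\partial_sf_j^w+\Lambda b_j\{|\xi|^2,f^w_j\}=w\,Q_j[f^w]+2\operatorname{Re}\Gamma_j[f]\,f_j^w,\qquad f^w(0)=f(0),
$$
has a solution on $[0,\tau]$, analytic in $w$ with values in each $C^k$. Moreover $f^1=f$.
\end{lemma}

\begin{proof}
Along characteristics this is a locally Lipschitz differential equation for the uniform norm. For $w=1$ its solution is $f$. Hence a solution exists on $[0,\tau]$ for some real $w_0>1$, and it is nonnegative. The coefficients of the formal solution $\sum w^nf_{(n)}$ are nonnegative. By induction in Duhamel's formula, its partial sums at $w_0$ are at most $f^{w_0}$. The series therefore converges for $|w|<w_0$. Derivatives are bounded by Leibniz's rule and Gr\"onwall's lemma.
\end{proof}

Write $\widetilde\Gamma_j[a](s)=\Op(\Gamma_j[a(s)]\circ\Phi_j^s)$, and define $\widetilde Q_j$ similarly. We deform \eqref{profile}, on the grid, into
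\begin{equation}\label{deformed}
\partial_sv_j=z\,\mathcal N_j(v)+D_j(z,s)v_j,\qquad D_j(z)=\widetilde\Gamma_j[f]-z^2\,\widetilde\Gamma_j[f^{z^2}].
\end{equation}
Note that $D(1)=0$. The \emph{renormalised Dyson series} $\sum_nz^nv^n$ is the formal solution of \eqref{deformed} in the real parameter $z$. Its coefficient $v^n$ is a polynomial of degree at most $2n+1$ in the data.

\subsection{Kernels and graphs}
A \emph{label} is an element of $\{\su,\sr\}\times\{1,2\}$. The type $\sr$ marks the output of a nonlinear term, and $\su$ an input. The second index $\gamma$ distinguishes two copies of \eqref{deformed}, with parameters $z_1,z_2$ and the same data.

A \emph{kernel} $G$ consists of a function $G(s,s')$ from $\I^2$ to the operators on $\cH$, for each colour and each pair of labels. Kernels are composed colour by colour, by summing over the intermediate label and integrating over the intermediate time. We call $\phi(s)\phi'(s')A$ an \emph{atom} if $|\phi|,|\phi'|\leq1$. Summing over colours and labels, we define
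$$
\|G\|_p=\inf\Big\{\sum_k\|A_k\|_{S_p}:\ G=\sum_k\phi_k\phi_k'A_k\Big\},\qquad
\|\Sigma\|_p^*=\sup_{|\phi|,|\phi'|\leq1}\Big\|\iint\phi(s)\phi'(s')\Sigma(s,s')\Big\|_{S_p},
$$
the infimum being over decompositions into atoms. Then
\begin{equation}\label{compose}
\|G\Sigma G'\|_p\leq\|G\|_\infty\|\Sigma\|_p^*\|G'\|_\infty,\qquad\|G\|_\infty\leq\|G\|_p\leq N^{1/p}\|G\|_\infty .
\end{equation}
Moreover $\|\one_{s>s'}\|_\infty\lesssim L^2$. Indeed, $\one_{s>s'}$ is the sum over $O(L^2)$ dyadic scales of $\sum_J\one_{J_+}(s)\one_{J_-}(s')$, where $J_\pm$ are the halves of $J$. Each such sum is an average of atoms, as one sees by inserting random signs.

A \emph{two-point graph} is a connected graph with black and white vertices, each having one leg of every colour. Every edge joins a black and a white leg of the same colour. One black and one white leg are left free.

The \emph{amplitude} $\Sigma_\cG(G)$ of such a graph $\cG$ is the following kernel. Give a time to every vertex and a label to every leg. At each vertex, one leg, of colour $j$ say, must have a label $(\sr,\gamma)$, and the other three the label $(\su,\gamma)$. The vertex carries $i\sigma_jz_\gamma\Theta(s)$ if it is black, and $-i\sigma_jz_\gamma\overline{\Theta(s)}$ if it is white. Each edge carries $G$, whose first (row) variables sit at the black end. One sums over everything except the variables of the free legs, and the white free leg gives the row variables of $\Sigma_\cG$.

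Let $E_z(s)$ solve $\partial_sE_z=D(z)E_z$ with $E_z(0)=1$, and let $R_z(s,s')=\one_{s>s'}E_z(s)E_z(s'+\eta)^{-1}$. The \emph{bare kernel} $G_0$ has the entries
\begin{equation}\label{bare}
G_0^{\su\gamma,\sr\gamma}=R_{z_\gamma}(s,s'),\qquad G_0^{\sr\gamma,\su\gamma}=R_{\overline{z_\gamma}}(s',s)^*,\qquad G_0^{\su\gamma,\su\gamma'}=E_{z_\gamma}(s)\,C_j\,E_{\overline{z_{\gamma'}}}(s')^*,
\end{equation}
and all others vanish. It is \emph{causal}: an edge with an end of type $\sr$ vanishes unless its other end has type $\su$ and is strictly later.

Consider the formal series $\mathbf G=G_0+\sum_\cG G_0\Sigma_\cG(G_0)G_0$. Then
\begin{equation}\label{wick}
\mathbf G^{\su1,\su2}(s,s')=\sum_{n,n'}z_1^nz_2^{n'}\,\E\,v^n(s)v^{n'}(s')^* .
\end{equation}
Indeed, by causality, the edges with an end of type $\sr$ form two trees, rooted at $s$ and $s'$. These are the trees given by iterating Duhamel's formula, and the remaining edges form a Wick pairing of their leaves. There are no symmetry factors, because legs are distinguished by their colours. The two trees are always joined, since each has an odd number of leaves.

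Joining the free legs of $\cG$ by an edge $e_0$ gives a $4$-regular graph, all of whose edge cuts are even. We call $\cG$ a \emph{skeleton} if all these cuts have at least four edges. Every two-point graph is uniquely a chain of bridgeless ones. Every bridgeless one is obtained from a unique skeleton by inserting two-point graphs in the edges other than $e_0$: the vertices of the skeleton are those which no cut of two edges separates from the ends of $e_0$. This gives Dyson's equation
\begin{equation}\label{dyson}
\mathbf G=G_0+G_0\sum_{\cG\text{ skeleton}}\Sigma_\cG(\mathbf G)\ \mathbf G,
\end{equation}
which determines $\mathbf G$ order by order in $(z_1,z_2)$.

The skeletons with two vertices, joined by three edges, are the \emph{melons}, and $\Sigma_2$ denotes the sum of their amplitudes. Larger skeletons have no triple edge, even when $e_0$ is counted. We write $\Sigma_{\geq4}$ for the sum over skeletons with between $4$ and $2L^2$ vertices, and $\Sigma=\Sigma_2+\Sigma_{\geq4}$.

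A \emph{rung} consists of two vertices joined by two \emph{inner} edges. Choosing one outer leg at each vertex as an input makes it an operator $Y(s,s')$ on $\cH\otimes\cH=S_2$. The rung is \emph{straight} if the two inputs have the same colour, and \emph{crossed} otherwise. The differential $\Sigma_2'(G)$ is a sum of straight rungs. A \emph{ladder} of length $m\geq1$ is a sequence of $m$ straight rungs, the outputs of each being joined to the inputs of the next.

\subsection{The kinetic kernel}
From now on $|z_1|,|z_2|\leq1+c$ with $c$ small, and all bounds are uniform in $z$. With $w=z_\gamma z_{\gamma'}$, define $\Sigma_{kin}$ by
$$
\Sigma_{kin}^{\sr\gamma,\su\gamma}=z_\gamma^2\,\widetilde\Gamma[f^{z_\gamma^2}]\,\delta(s-s'),\qquad
\Sigma_{kin}^{\sr\gamma,\sr\gamma'}=w\,\widetilde Q[f^w]\,\delta(s-s'),
$$
and $\Sigma_{kin}^{\su\gamma,\sr\gamma}(z)=\Sigma_{kin}^{\sr\gamma,\su\gamma}(\overline z)^*$, the other entries being zero. The \emph{kinetic kernel} $K$ is the solution of
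\begin{equation}\label{defK}
K=G_0+G_0\Sigma_{kin}K .
\end{equation}
By the choice of $D$, it is given by \eqref{bare} with two changes. First, $E_z$ is replaced by the solution $E$ of $\partial_sE=\widetilde\Gamma[f]E$, $E(0)=1$. Second, $C_j$ is replaced by
$$
C_j+w\int\one_{t<s}\one_{t<s'}\,E(t+\eta)^{-1}\,\widetilde Q[f^w](t)\,\big(E(t+\eta)^{-1}\big)^*\,dt .
$$
In particular $K$ is causal and $\|K\|_\infty\prec1$.

By the composition rule and Gr\"onwall's lemma, $E(s)^{\pm1}=\Op(\exp\pm\int_0^s\Gamma[f]\circ\Phi^t\,dt)+O(\ep)$ in the Lipschitz norm in $s$. Lipschitz functions of $s$ are superpositions of the functions $\one_{t<s}$. Multiplying symbols instead of operators therefore gives a causal kernel $K^\flat$ with
\begin{equation}\label{Kflat}
\|K-K^\flat\|_\infty\prec\ep .
\end{equation}
We shall use three properties of $K^\flat$.
\begin{itemize}
\item On each of the sets $\{s>s'\}$, $\{s=s'\}$, $\{s<s'\}$, it is the quantisation of a symbol which is smooth in all variables.
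\item As $s'\to s$, the symbol of the entry $(\su\gamma,\su\gamma')$ tends to $f^w(s)\circ\Phi^s$, by Lemma~\ref{lem:wild}. The other nonzero entries tend to $1$ on their support.
\item By Fourier series in $(s,s')$ and Taylor series in $z$, it is a sum of atoms $\phi_k\phi_k'\Op(a_k)$, where the $a_k$ do not depend on $z$ and $\sum_k\|a_k\|_{C^l}\prec1$ for every $l$.
\end{itemize}

\section{Convergence on the kinetic time scale}\label{sec:convergence}

In this section we prove both theorems, assuming Propositions~\ref{pr:resonance} and~\ref{pr:skeleton}.

\subsection{Estimates on vertices, ladders and skeletons}
For a tensor with four legs, $\|\cdot\|_{k|4-k}$ denotes its largest norm as an operator from $k$ of the legs to the others. The next proposition is proved in Sections~\ref{sec:short}--\ref{sec:laplace}.

\begin{proposition}\label{pr:resonance}
The following holds in the setting of Theorem~\ref{thA}. It holds in that of Theorem~\ref{thB} outside a set of $\zeta$ of measure $O(\ep^\infty)$. Below, $|\phi|,|\phi'|\leq1$ are arbitrary.
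\begin{itemize}
\item[(a)] Vertices satisfy
\begin{equation}\label{vertex}
\Big\|\int\phi\,\Theta\Big\|_{1|3}\prec1,\qquad\Big\|\int\phi\,\Theta\Big\|_{2|2}\lesssim\ep^c .
\end{equation}
\item[(b)] Let $Y$ be a rung whose inner edges carry $K^\flat$. If it is crossed, then $\|\iint\phi\phi'Y\|_{S_2\to S_2}\lesssim\ep^c$. If it is straight, the same bound holds for $Y-Y_0$, where
\begin{equation}\label{Y0}
\|Y_0(s,s')\|_{S_p\to S_p}\lesssim T\langle T(s-s')\rangle^{-\frac d2-\frac dp},\qquad2\leq p\leq\infty,
\end{equation}
and $Y_0$ vanishes whenever an inner edge vanishes by causality.
\item[(c)] For every kernel $F$, $\ \|K^\flat(\Sigma_2(K^\flat)-\Sigma_{kin})F\|_\infty\lesssim\ep^c\|F\|_\infty$.
\end{itemize}
\end{proposition}

After expanding its edges into atoms, a melon or a rung is the composition of a vertex with one input and a vertex with three inputs. By \eqref{vertex}, its integral against $\phi\phi'$ is thus bounded by $L^C$ times the product of the norms $\|\cdot\|_\infty$ of its edges. Hence, for $p=2$ and $p=\infty$, and by interpolation in between,
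\begin{equation}\label{crude}
\|\Sigma_2(G_1,G_2,F)\|_p^*\prec\|G_1\|_\infty\|G_2\|_\infty\|F\|_p .
\end{equation}

Let $\cL_0F=K(Y_0F)K$, where $Y_0$ is summed over the straight rungs of $\Sigma_2'(K^\flat)$. The integral of $Y-Y_0$ is $O(\ep^c)$ on $S_2$, and it is $\prec1$ on $S_\infty$ by \eqref{Y0} and \eqref{crude}. Interpolating and using \eqref{Kflat}, we get for $\|G-K\|_\infty\leq1$
\begin{equation}\label{closeL}
\|G(\Sigma_2'(G)F)G-\cL_0F\|_p\prec\big(\ep^{c/p}+\|G-K\|_\infty\big)\|F\|_p .
\end{equation}

\begin{lemma}[Ladders]\label{lem:ladder}
Fix $2\leq p<\infty$ and $\theta>0$. There is $C_0$ with the following property, for operator norms relative to $\|\cdot\|_p$. If each of $\cL_1,\dots,\cL_m$ is within $L^{-C_0}$ of $\cL_0$, or of one of its colour blocks, then $\|\cL_1\cdots\cL_m\|\prec\theta^m$ uniformly in $m$.
\end{lemma}

\begin{proof}
Consider first an unperturbed product. Let $t_i$ be the later of the two times in the $i$-th rung. A vertex at time $t_i$ has a leg of type $\sr$, whose edge must lead to a strictly later vertex. Hence $t_i<\max(t_{i-1},t_{i+1})$ for $1<i<m$, so $(t_i)$ first decreases and then increases.

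We bound the two outermost kernels $K$ by \eqref{compose}, and all the others pointwise. The right side of \eqref{Y0} has a bounded integral in $s-s'$. The product therefore has norm
$$
\prec C^m\sum_{k=0}^m\frac{\tau^m}{k!\,(m-k)!}\lesssim(\theta/2)^m .
$$
Expanding a perturbed product then gives at most $\sum_k\binom mkL^{C(k+1)-C_0k}(\theta/2)^{m-k}\leq L^C\theta^m$.
\end{proof}

The following is proved in Section~\ref{sec:skeleton}.

\begin{proposition}\label{pr:skeleton}
There is $C_0$ such that $\|\Sigma_{\geq4}(G)\|_\infty^*\leq1$ whenever $\|G-K\|_\infty\leq L^{-C_0}$. Moreover,
$$
\|\Sigma_{\geq4}(K)\|_\infty^*\lesssim\ep^c,\qquad\|\Sigma_{\geq4}'(K)F\|_2^*\lesssim\ep^c\|F\|_2 .
$$
\end{proposition}

\subsection{Convergence of the Dyson series}

\begin{proposition}\label{pr:dyson}
Let $f^w=\sum w^nf_{(n)}$. For $n,n'\leq L^2$ and $s\in\I$,
$$
\big\|\E\,v^n(s)v^{n'}(s)^*-\one_{n=n'}\Op(f_{(n)}(s)\circ\Phi^s)\big\|\lesssim\ep^c(1+c)^{-n-n'} .
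$$
This is uniform over covariances $C_j=\Op(f_j(0))+O(\ep)$.
\end{proposition}

\begin{proof}
We solve $G=K+K(\Sigma(G)-\Sigma_{kin})G$ for $G=K+F$. Set $S=\Sigma(K)-\Sigma_{kin}$ and $\cL F=K(\Sigma'(K)F)K$. The equation reads
\begin{equation}\label{fixed}
(1-\cL)F=KSK+KSF+\mathcal Q(F),
\end{equation}
where $\mathcal Q$ vanishes to second order. The polynomial $\Sigma$ is $\prec1$ on the ball of Proposition~\ref{pr:skeleton}. By Cauchy's estimates, $\mathcal Q$ is Lipschitz with constant $\prec r$ on $\{\|F\|_\infty\leq r\}$, for $r\leq\frac12L^{-C_0}$. By Propositions~\ref{pr:resonance}(c) and~\ref{pr:skeleton}, together with \eqref{Kflat}, there is $c_1>0$ such that $\|KSF\|_\infty\lesssim\ep^{c_1}\|F\|_\infty$ for all $F$.

Fix $p<\infty$ with $N^{1/p}\leq\ep^{-c_1/4}$. The operator $\Sigma'_{\geq4}(K)$ is $O(\ep^c)$ for the exponent $2$, and $\prec1$ for the exponent $\infty$. With \eqref{closeL}, this shows that $\cL-\cL_0$ has norm $\prec\ep^{c/p}$ for $\|\cdot\|_p$. By Lemma~\ref{lem:ladder}, $(1-\cL)^{-1}$ has norm $\prec1$ for $\|\cdot\|_p$. By \eqref{compose}, it has norm $\prec\ep^{-c_1/4}$ for $\|\cdot\|_\infty$.

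Thus \eqref{fixed} is solved by contraction in $\{\|F\|_\infty\leq\ep^{c_1/2}\}$, and the solution is analytic in $z$. By \eqref{defK}, it satisfies $G=G_0+G_0\Sigma(G)G$. Each vertex carries a factor $z_\gamma$, so \eqref{dyson} shows that $G$ and $\mathbf G$ have the same coefficients up to total order $2L^2$. We conclude by \eqref{wick}, \eqref{Kflat} and Cauchy's estimates in $z$.
\end{proof}

\subsection{Control of the remainder, proof of Theorems~\ref{thA} and~\ref{thB}}
Let $v^{app}=\sum_{n\leq L^2}v^n$, interpolated linearly between grid points. By Proposition~\ref{pr:dyson}, it satisfies \eqref{goal}. It remains to compare it with the true solution $v$.

\step1{Pathwise bounds.} Proposition~\ref{pr:dyson} gives $\E\|v^n(s)\|^2\lesssim N(1+c)^{-2n}$. This bound also holds for the data $v(0)+hg$, where $|h|\leq\ep$ and $g$ is an independent standard Gaussian vector. The map $h\mapsto v^n$ is a polynomial of degree at most $2n+1$. Bernstein's inequality at $h=0$ therefore gives
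$$
\E\|\nabla v^n(s)\|_{S_2}^2\lesssim\ep^{-C}(1+c)^{-2n},
$$
where $\nabla$ is the differential with respect to the data. For a small $c_2>0$, set
$$
y(s)=\sum_{n\leq L^2}(1+c_2)^n\big(\|v^n(s)\|+\|\nabla v^n(s)\|_{S_2}\big).
$$
By Gaussian hypercontractivity, passing from the second moment to the moment of order $2+c_2$ costs a factor $(1+c_2)^{n+1}$ in the $n$-th term. Hence $\E\,y(s)^{2+c_2}\leq\ep^{-C}$.

Equation \eqref{deformed} gives $|\partial_sy|\leq\ep^{-C}(1+y)^3$. Let $y_*$ be a large negative power of $\ep$. If $y(0)\leq y_*/2$ and $y$ reaches $y_*$, then $y\geq y_*/2$ during a time $\ep^Cy_*^{-2}$, so that $\int y^{2+c_2}\geq\ep^Cy_*^{c_2}$. By Markov's inequality, for every $A$ there is $C_A$ such that $\sup y\leq\ep^{-C_A}$ with probability at least $1-\ep^A$.

\step2{Stability.} We work on this event. The Taylor coefficients of $D$ decay geometrically, and they add up to $D(1)=0$. Summing the equations for the $v^n$, we see that the error made by $v^{app}$ on the grid only contains terms of total order larger than $L^2$. It is thus $O(\ep^{-C}(1+c_2)^{-L^2})$. Consequently $v^{app}$ solves \eqref{profile}, in continuous time, up to $O(\ep^\infty)$. In the same way, $\nabla v^{app}$ solves the equation linearised around $v^{app}$ up to $O(\ep^\infty)$.

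Let $\mathcal S(s)$ be the exact propagator of this linearised equation from time $0$. It preserves the symplectic form $\sum_j\sigma_j\operatorname{Im}\langle\cdot,\cdot\rangle$, so $\|\mathcal S(s)^{-1}\|=\|\mathcal S(s)\|$. Duhamel's formula gives
$$
\|\mathcal S(s)\|\leq\|\nabla v^{app}(s)\|+O(\ep^\infty)\sup_{s'\leq s}\|\mathcal S(s')\|^2 .
$$
By continuity, $\|\mathcal S(s)^{\pm1}\|\leq2\ep^{-C_A}$. Duhamel's formula for $v-v^{app}$ and a second continuity argument now give $\sup_s\|v-v^{app}\|=O(\ep^\infty)$.

Finally, $\|v(s)\|=\|v(0)\|$ and $\|v^{app}(s)\|$ have moments of order $2+c_2$ bounded by $\ep^{-C}$. For $A$ large, the exceptional event thus contributes $O(\ep)$ to both covariances. This proves \eqref{goal}. The almost sure statement in Theorem~\ref{thB} follows from the Borel--Cantelli lemma.\qed

\section{Upper bounds for skeleton graphs}\label{sec:skeleton}

This section is devoted to the proof of Proposition~\ref{pr:skeleton}. Fix a skeleton $\cG$ with at least four vertices, closed by the edge $e_0$. We treat two configurations at once.
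\begin{itemize}
\item To bound $\|\Sigma_\cG\|_\infty^*$, one half of $e_0$ is the input and the other is the output.
\item To bound $\|\Sigma_\cG'(K)F\|_2^*$, we cut the edge $e\neq e_0$ which carries $F$. Its two halves are the inputs, and the halves of $e_0$ are the outputs.
\end{itemize}
We attach the outputs to an auxiliary vertex $o$. The other vertices are then removed in turn, keeping the remaining graph connected. Degrees refer to the remaining graph. The legs of a vertex which do not belong to that graph are \emph{incoming}. Removing a vertex amounts to applying it as an operator from its incoming legs to the others.

\subsection{The algorithm}
The blocks of a connected graph are its bridges and its maximal $2$-connected subgraphs, a double edge being counted as $2$-connected. We call the latter \emph{cyclic} blocks. The \emph{gate} of a block is its vertex closest to $o$, and its other vertices are \emph{internal}. Every vertex other than $o$ is internal to exactly one block. The gate of a cyclic block has degree $2$ or $3$ in that block.

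Initially there is a single cyclic block, and it contains all the vertices of $\cG$. Indeed, suppose that $\cG$ minus one edge had a cut vertex. Since cuts of $\cG$ have at least four edges, this vertex would have at least three edges towards each side, which is impossible. The skeleton property also gives:
\begin{equation}\label{four}
\text{at least four legs leave any nonempty set of internal vertices of a cyclic block.}
\end{equation}
Incoming legs are counted here.

We always work on a block $\cB$ with no other block attached to its internal vertices. We proceed depth first: once $\cB$ is begun, all its internal vertices are removed before any other vertex. If $\cB$ is a bridge, we remove its internal vertex, which has degree $1$. Let now $\cB$ be cyclic, with gate $g$.

\emph{Rule 0.} If some internal vertex has degree $2$, remove it.

Otherwise, let $\cA$ be the set of internal vertices of degree $3$. It is nonempty by \eqref{four}. It splits into \emph{pieces}: rungs, that is pairs joined by a double edge, and the remaining vertices, called \emph{singles}. A rung has one incoming leg at each vertex, so it is either straight or crossed. A piece is \emph{far} if it contains no neighbour of $g$.

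\emph{Rule 1.} If there is a far piece, remove one. Prefer singles and crossed rungs. Failing that, prefer a rung which continues the ladder of the previous step.

\emph{Rule 2.} Otherwise, remove any piece, if possible one which leaves $g$ with degree at least $2$ in what remains of $\cB$.

The removal of a vertex of degree $2$ or of a crossed rung is called a \emph{gain}.

After the removal of a piece $P$, the graph $\cB-P$ is connected, and its vertices other than $g$ have degree at least $2$. There is at least one such vertex, since $\cG$ is bipartite and has no triple edge. Hence $\cB-P$ contains a cycle. A removal of a piece which is not a gain is called
\begin{itemize}
\item \emph{quiet} if $\cB-P$ is $2$-connected;
\item a \emph{shift} if $g\neq o$, and $\cB-P$ is not $2$-connected but has only one cyclic block;
\item a \emph{split} otherwise.
\end{itemize}
If $\cB-P$ has only one cyclic block and is not $2$-connected, then it has a leaf, which must be $g$. This happens at most once for $g=o$. So every split, except possibly one, creates at least two cyclic blocks.

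\begin{lemma}\label{lem:shift}
At a shift, $g$ has degree $2$ in $\cB$, and $\cA$ consists of its two neighbours $x,x'$. If $x$ is removed, the new cyclic block is $\cB-\{x,g\}$, with gate $x'$ of degree $2$. Its internal vertices of degree less than $4$ are neighbours of $x$.
\end{lemma}

\begin{proof}
A shift only occurs under Rule 2, when the removal of any piece makes $g$ a leaf. Let $Z$ be the set of internal vertices of degree $4$.

If $g$ has degree $3$, then $\cA$ is one vertex, doubly joined to $g$. Exactly two legs then leave $Z$, contradicting \eqref{four}. So $g$ has degree $2$, and there are one or two pieces, each joined to $g$ by one edge.

Unless there are two singles, at most three legs leave $Z$, so that $Z$ is empty. This is impossible in each case. With one piece, the second edge of $g$ has no endpoint. With a single and a rung, their three remaining legs cannot be matched. Two rungs would close a cycle of length five with $g$.

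Hence $\cA=\{x,x'\}$, and these vertices are not adjacent. The graph $\cB-\{x,g\}$ has no leaf and only one cyclic block, so it is $2$-connected.
\end{proof}

A \emph{run} is a maximal sequence of consecutive shifts. By Lemma~\ref{lem:shift}, a run of length $m$ comes with pairs $\{x_i,x_i'\}$, $1\leq i\leq m$, such that both vertices of a pair are adjacent to both vertices of the next. We group the removals of straight rungs into maximal ladders, removed in consecutive steps.

\begin{lemma}\label{lem:count}
Let $n_g$ be the number of gains, and let $h$ be $n_g$ plus the number of shifts. Then $n_g\geq1$, and there are $O(n_g)$ runs. There are $O(h)$ ladders, and $O(h)$ vertices outside the ladders.
\end{lemma}

\begin{proof}
\step1{Splits and runs.} Follow a cyclic block through quiet steps and shifts, until a gain or a split occurs. These sequences are the nodes of a tree. Its leaves end with gains. The nodes ending with splits, except possibly one, have at least two children. So $n_g\geq1$, and there are $O(n_g)$ sequences.

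Each sequence contains at most one run. To see this, let the \emph{width} of a block be the number of legs leaving its set of internal vertices. It equals $4$ just before and just after a shift. After a run the gate has degree $2$, so later quiet steps remove far pieces. The first such piece is a single, by Lemma~\ref{lem:shift}, and its removal raises the width to $6$. Removing far pieces never lowers the width, so no further shift occurs.

It follows that there are $O(h)$ steps on cyclic blocks which are not quiet, and that they create $O(h)$ cyclic blocks in total.

\step2{Vertices outside the ladders.} Let $x$ be removed with degree $1$, and consider its degree in the block to which it is internal. With at most one exception, this degree is initially at least $3$. Charge $x$ to the first step at which it falls below $3$. This step removes a vertex or a rung $P$ from a cyclic block $\cB$. Either $x$ is a neighbour of $P$, or it is a cut vertex of $\cB-P$ of degree at least $3$.

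If the step is quiet, only neighbours are charged, and the next step is then a gain. In general, each end block of $\cB-P$ contains a neighbour of $P$ which is not a cut vertex. So the block tree of $\cB-P$ has at most three leaves. A cut vertex of degree at least $3$ lies in a cyclic block or in three blocks. The step is thus charged $O(1+k)$ times, where $k$ is the number of cyclic blocks that it creates. By Step 1, $O(h)$ vertices are removed with degree $1$.

The total number of incoming legs, including those at $o$, is the same at the start and at the end. It decreases by $2$ when a vertex of degree $1$ is removed, increases by $2$ when a single is removed, and is otherwise unchanged. So $O(h)$ singles are removed as well.

\step3{Ladders.} Only $O(h)$ vertices are ever the gate of a cyclic block. Let $P$ be the last rung of a ladder. Discarding $O(h)$ ladders, we may assume that $P$ is at distance at least $4$ from all these gates, that its removal is quiet, and that the next step removes a straight rung.

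Let $x$ be a vertex joined to an output of $P$. After the removal of $P$ it belongs to $\cA$, and its piece is far. By Rule 1, this piece is a straight rung $\{x,x'\}$ which does not continue the ladder. So $x'$ is not joined to $P$, and it was already in $\cA$. It was then a far single, because $x$ had degree $4$. Rule 1 would have preferred it to $P$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:skeleton}}
Fix a small $\theta>0$, let $\|G-K\|_\infty\leq L^{-C_0}$, and set $\beta=\ep^c+\|G-K\|_\infty$. We expand into atoms the $O(h)$ edges which are inside neither a ladder nor a crossed rung. This costs $L^{Ch}$. The time integrals then factorise, and the amplitude becomes the composition of the operators given by the algorithm, each tensored with an identity.

A vertex of degree $1$ or $3$ has norm $\prec1$. A gain has norm $\prec\beta$, by Proposition~\ref{pr:resonance} and the bound on rungs stated after it. A ladder of length $m$ has norm $\prec\theta^m$, by \eqref{crude}, \eqref{closeL} and Lemma~\ref{lem:ladder} with $p=2$. If the ladders have lengths $m_1,m_2,\dots$, the amplitude is therefore at most
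$$
L^{Ch}\beta^{n_g}\theta^{\sum m_i}.
$$

Long runs give an additional gain. Consider a run of length $m$, and let $Z_i$ be the set of internal vertices at its $i$-th shift. The vertices of $Z_i$ are removed consecutively, and they form an operator with two inputs and two outputs. Moreover $Z_i\setminus Z_{i+1}=\{x_i,x_i'\}$.

The Hilbert--Schmidt norm of the operator $Z_m$ is at most $N$ times its operator norm. We regard it as a vector in $\cH^{\otimes4}$, and apply to it the pairs $\{x_i,x_i'\}$ for $i=m-1,\dots,1$. Each of these vertices now has two inputs and two outputs. By \eqref{vertex}, this bounds the Hilbert--Schmidt norm of $Z_1$, hence its operator norm, with an extra factor $N\ep^{2c(m-1)}$. This factor is at most $\beta^m$ once $m$ exceeds a constant. There are $O(n_g)$ runs, so the shorter ones contain $O(n_g)$ shifts in all. The amplitude is thus at most
$$
L^{Ch}\beta^{ch}\theta^{\sum m_i}.
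$$

By Lemma~\ref{lem:count}, the pair $(\cG,e)$ is determined by a graph with $O(h)$ vertices, together with the lengths and colours of $O(h)$ ladders. For given $h$ and $(m_i)$, there are at most $(Ch)^{Ch}C^{\sum m_i}$ possibilities, and $h\leq2L^2$. We choose $\theta$ small and then $C_0$ large. The sum over all skeletons is bounded by $\sum_{h\geq1}(L^C\beta^c)^h$. This is at most $1$, and it is $O(\ep^c)$ when $G=K$.\qed

\section{Resonance estimates: short time lags}\label{sec:short}

We now turn to Proposition~\ref{pr:resonance}. In a melon or a rung, let $s$ and $s'$ be the times of the white and black vertices, and call $\ell=T(s-s')$ the \emph{lag}. Distances are measured in $M_\ep$ unless stated otherwise.

\subsection{The short part}
Let $\rho=\ep^{-\kappa_0}$, with $\kappa_0>0$ small depending on $d$ and $\nu$. Let $\iota$ be the indicator function of $\{\dist(x,\partial M_\ep)\geq\rho^2\}$, so that $\iota=1$ if $M$ is closed. We define a threshold $\ell_*\geq\rho$, and the \emph{short part} $Z^{sh}$ of a melon or rung $Z$, as follows.
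\begin{itemize}
\item For Theorem~\ref{thA}, $\ell_*=c_0/\ep$ with $c_0$ small. We divide $[0,\tau]$ into $O(1)$ equal intervals of length at most $\ell_*/(2T)$. Then $Z^{sh}$ is the restriction of $Z$ to times in equal or adjacent intervals.
\item For Theorem~\ref{thB}, $\ell_*=\max(\rho,\ep^{-\kappa'})$ with $\kappa<\kappa'<\min(1,2\kappa)$. In case (i) we require $2\kappa\leq\kappa_0$, so that $\ell_*=\rho$. To obtain $Z^{sh}$, we average over the $\zeta$ of the colours of the inner edges, restrict to $|\ell|\leq\ell_*$, and insert $\iota$ at both vertices.
\end{itemize}
Thus $\ell_*>\rho$ only occurs when $M$ is closed and $d\geq3$.

An inner edge carrying $\Op(a)$ contributes the integral kernel $P(y,x)$ of $\chi U_i(s')\Op(a)U_i(s)^*\chi$, where $x,y$ are the positions of the white and black vertices. Averaging over $\zeta_i$ replaces $H_i$ by $-\Delta$, and multiplies $a$ by $\E\exp(i\sigma_i\ell\ep^\kappa|\xi|^{2-\kappa}\zeta)$. On the support of $\chi$, this factor is bounded in every $C^k$. It equals $1+O(\ell\ep^\kappa)$, and it is $O(\ep^\infty)$ for $|\ell|\geq\ell_*$.

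We use the following standard facts, where $P$ is an inner edge of a short part.
\begin{itemize}
\item[(P1)] The heat kernel bound gives $\sum_{e_n\in\cH}e_n(x)^2\lesssim1$. Hence the integral kernel of an operator $A$ on $\cH$ is $O(\|A\|)$, both pointwise and in $L^2$ of either variable.
\item[(P2)] For $|\ell|\leq\rho$, $P(y,x)=O(\ep^\infty)$ unless $\dist(x,y)\leq\rho^2$. Where $\iota=1$, $P$ is pseudodifferential with symbol $\chi^2e^{i\ell b_i|\xi|^2}a\circ\Phi_i^{-s}+O(\ep\rho^C)$. Finite speed of propagation for the wave equation reduces this to the case without boundary.
\item[(P3)] For $|\ell|\leq\ell_*$ and $\iota(x)=1$, we have $|P(y,x)|\lesssim\langle\ell\rangle^{-d/2}$. For $|\ell|\leq\rho$ this follows from (P2). On a closed manifold it is the dispersive estimate of \cite[Lemma 2.5]{BGT}, valid for $|\ell|\leq c_0/\ep$, composed with $\Op(a)$, which is bounded on $L^1$.
\end{itemize}

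\begin{lemma}\label{lem:melon}
Let $Z$ be a melon of colour $j$, without its scalar factors, whose edges carry $\Op(a_i)$. Then $\|Z^{sh}(s,s')\|\lesssim T\langle\ell\rangle^{-d/2}$, and
\begin{equation}\label{melon}
\Big\|Z^{sh}-T\,\one_{|\ell|\leq\rho}\Op\big(q_j^\ell[a\circ\Phi^{-s}]\circ\Phi_j^s\big)\Big\|_\infty^*\lesssim\ep^c .
\end{equation}
The constants are bounded by $\prod_i\|a_i\|_{C^k}$ for a fixed $k$.
\end{lemma}

\begin{proof}
We have $Z^{sh}=TU_j(s)^*\chi\iota B\iota\chi U_j(s')$, where $B$ has the kernel $\prod_{i\neq j}P_i(y,x)$. Apply Schur's test, with (P3) for one factor and (P1) for the other two. This gives the first bound. It also shows that the lags $\rho<|\ell|\leq\ell_*$, which only occur for $d\geq3$, contribute $O(\rho^{-1/2})$.

For $|\ell|\leq\rho$, a product of kernels corresponds to a convolution of symbols. By (P2), $\chi\iota B\iota\chi$ is thus, up to $O(\ep\rho^C)$ and up to the factors $\iota$, the operator with symbol $e^{-i\ell b_j|\xi|^2}q_j^\ell[a\circ\Phi^{-s}]$. If there is a boundary, the factors $\iota$ are removed by \eqref{layer} below and the Cauchy--Schwarz inequality.

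Writing $U_j(s')=U_j(s'-s)U_j(s)$ cancels the factor $e^{-i\ell b_j|\xi|^2}$. By \eqref{qdecay}, neglecting the perturbation \eqref{generic} in $U_j(s'-s)$ and in the $P_i$ costs $\int\langle\ell\rangle^{-d}\min(1,|\ell|\ep^\kappa)\,d\ell\prec\ep^\kappa$. Egorov's theorem concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:resonance}}
Given $k$ distinct colours and a function $h$ on $M_\ep$, let $W_k(h)$ be the best constant in
$$
\int\!\!\int_{M_\ep}\Big|h(x)\,\Big(\bigotimes_i\chi U_i(s)\,\Psi\Big)(x,\dots,x)\Big|^2dx\,ds\leq W_k(h)\|\Psi\|^2,\qquad\Psi\in\cH^{\otimes k}.
$$
For $i\neq j$, let $W'$ be the best constant in
$$
\int\big\|\one_{\dist(x,y)\leq\rho^2}\,\big(\chi U_i(s)\otimes\chi\overline{U_j(s)}\big)\Psi\big\|_{L^2}^2\,ds\leq W'\|\Psi\|^2 .
$$
The next lemma is proved in Sections~\ref{sec:generic} and~\ref{sec:laplace}.

\begin{lemma}\label{lem:geometry}
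We have
\begin{gather}
\sqrt T\,W_2(1)+\rho\,W'\lesssim\ep^c,\label{kato}\\
\ell_*^2\,W_1(1-\iota)\lesssim\ep^c.\label{layer}
\end{gather}
If $Z$ is a melon or a rung whose inner edges carry $\Op(a_i)$, then, in operator norm and for a fixed $k$,
\begin{equation}\label{long}
\sup_{|\phi|,|\phi'|\leq1}\Big\|\iint\phi\phi'\,(Z-Z^{sh})\Big\|\lesssim\ep^c\prod_i\|a_i\|_{C^k}.
\end{equation}
For Theorem~\ref{thB}, these bounds hold for the norms of the left sides in $L^q(d\zeta)$, with $q=L^2$.
\end{lemma}

We sum \eqref{melon} and \eqref{long} over the atoms of $K^\flat$. For Theorem~\ref{thB}, Minkowski's and Markov's inequalities then give these bounds, with a smaller $c$, outside a set of measure $O(\ep^\infty)$.

\medskip\noindent\emph{Proof of} (a). The square of $\|\int\phi\Theta\|_{1|3}$ is the norm of an integrated melon whose edges carry the identity. It is $\prec1$ by Lemma~\ref{lem:melon} and \eqref{long}. By the Cauchy--Schwarz inequality, $\|\int\phi\Theta\|_{2|2}\leq\sqrt T\max W_2(1)$.

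\medskip\noindent\emph{Proof of} (b). Up to the operators $\chi U$ on its outer legs, $Y^{sh}(s,s')$ multiplies functions of $(x,y)$ by $Tm$, where $m=\iota(x)\iota(y)P(y,x)P'(y,x)$. By (P3), $|m|\lesssim\langle\ell\rangle^{-d}$. This is \eqref{Y0} for $Y_0=Y^{sh}$ and $p=2$. By (P1) and (P3), $m$ is $O(\langle\ell\rangle^{-d/2})$ in $L^2$ of either variable. Schur's test and (P1) then give \eqref{Y0} for $p=\infty$, and we interpolate.

For a crossed rung, the lags $|\ell|>\rho$ contribute $O(\rho^{1-d})$ to $Y^{sh}$. For $|\ell|\leq\rho$, the function $m$ is bounded, and negligible unless $\dist(x,y)\leq\rho^2$. The two inputs have different colours, and so do the two outputs. By the Cauchy--Schwarz inequality at fixed $\ell$, these lags contribute $O(\rho W')$.

\medskip\noindent\emph{Proof of} (c). In \eqref{melon} we freeze the symbols of $K^\flat$ at time $s'$, at a cost $O(\rho/T)$. Up to $O(\ep^c)$ in $\|\cdot\|_\infty^*$, we obtain
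$$
\Sigma_2(K^\flat)(s,s')=T\one_{|\ell|\leq\rho}Z_\ell(s'),\qquad\|Z_\ell\|\lesssim\langle\ell\rangle^{-d}.
$$
We identify $Z_\ell$ according to the types of the free legs.

If both have type $\sr$, the three edges have type $\su\su$, and the symbol is $w\,q_j^\ell[f^w]$. If only the white one has type $\sr$, the black vertex has its leg of type $\sr$ on an inner edge, of colour $i$ say. This forces $\gamma=\gamma'$ and $\ell>0$, and gives $\sigma_i\sigma_jw\,q_j^\ell[(f^w)^{(i)}]$. The symmetric case gives the adjoint entry. If both have type $\su$, the melon vanishes by causality. All these symbols are composed with $\Phi_j^{s'}$. Hence
$$
\Sigma_{kin}=\delta(s-s')\Big(\int_{|\ell|\leq\rho}Z_\ell(s')\,d\ell+O(\ep^c)\Big).
$$

It remains to bound, for $|h|\leq\rho/T$, the kernel
$$
\int\big(K^\flat(t,s'+h)-K^\flat(t,s')\big)Z_\ell(s')F(s',t')\,ds' .
$$
The times $s'$ within $|h|$ of $0$ or $\tau$ contribute $\prec|h|\,\|Z_\ell\|\|F\|_\infty$. Elsewhere, by piecewise smoothness, the difference is the sum of a kernel of norm $\prec|h|$ and of a kernel of norm $\prec1$ supported in $|t-s'|\leq|h|$. For the latter, we write $s'=t+h'$ and integrate in $h'$ last. Both terms again contribute $\prec|h|\,\|Z_\ell\|\|F\|_\infty$. Integrating in $\ell$ gives (c).\qed

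\section{Resonance estimates for generic dispersion relations}\label{sec:generic}

We prove Lemma~\ref{lem:geometry} in the setting of Theorem~\ref{thB}, where $T=\ep^{-2-\nu}$. Only the modes in the support of $\chi$ are involved.

\subsection{Eigenfunction bounds}
On the original manifold, with or without boundary, $\|e_n\|_{L^p}\lesssim\mu_n^{d(1/2-1/p)-1/2}$ for $8\leq p\leq\infty$ \cite{So,SS}. On $M_\ep$ this reads $\|e_n\|_{L^p}\lesssim\ep^{1/2}$. Interpolating with $L^2$, we get
\begin{equation}\label{sogge}
\|e_n\|_{L^\infty}^2\lesssim\ep,\qquad\|e_n\|_{L^4}^4\lesssim\ep^{4/3},\qquad\|e_n\|_{L^6}^6\lesssim\ep^{8/3}.
\end{equation}
By \cite[Lemma 3.2]{HT}, the integral of $e_n^2$ over the hypersurface of $M$ at a small distance $r$ from $\partial M$ is $O(\mu_n^2r^2)$. On $M_\ep$ this gives
\begin{equation}\label{ht}
\|(1-\iota)e_n\|_{L^2}^2\lesssim\ep\rho^6 .
\end{equation}

\subsection{Proof of \eqref{kato} and \eqref{layer}}
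Write $\nz{X}$ for the norm of $\|X\|$ in $L^q(d\zeta)$, with $q=L^2$, and $\E_i$ for the average over $\zeta_i$. Let $X_n,X_n'$ be matrices of size at most $e^{CL^2}$, which depend on $\zeta_i$ only through $\zeta_{i,n}$. Set $y=\max_n(\|X_n\|+\|X_n'\|)$.

We use the noncommutative Khintchine inequality \cite[Section 9.8]{Pi}. It bounds the $L^q(S_q)$ norm of a sum $\sum\pm B_n$ with random signs by $C\sqrt q$ times the $S_q$ norms of $(\sum B_n^*B_n)^{1/2}$ and $(\sum B_nB_n^*)^{1/2}$. For our matrices, the $S_q$ norm is equivalent to the operator norm. After symmetrisation, we get
\begin{equation}\label{nck}
\nz{(1-\E_i)\textstyle\sum X_n'^*X_n}\prec\nz{y^2}^{1/2}\Big(\nz{\textstyle\sum X_n^*X_n}+\nz{\textstyle\sum X_n'^*X'_n}\Big)^{1/2}.
\end{equation}
Taking $X'=X$ and solving the resulting inequality,
\begin{equation}\label{chernoff}
\nz{\textstyle\sum X_n^*X_n}\prec\nz{\E_i\textstyle\sum X_n^*X_n}+\nz{y^2}.
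\end{equation}

Let $X:L^2(\I\times M_\ep)\to\cH^{\otimes k}$ be the adjoint of the operator which defines $W_k(h)$. Let $X_n$ be its component on the mode $e_n$ of one colour $i$. Then $X^*X=\sum X_n^*X_n$ and $\|X_n\|^2\lesssim W_{k-1}(he_n)$, with $W_0(h)\lesssim\|h\|_{L^2}^2$.

At fixed times, $X^*X$ has norm $O(\|h\|_\infty^2)$ by (P1). The average $\E_i$ multiplies this bound by a rapidly decreasing function of $\ep^\kappa\ell$. Hence $\|\E_iX^*X\|\lesssim\|h\|_\infty^2/(\ep^\kappa T)$. A maximum over $n$ only costs a factor $N^{1/q}\lesssim1$. By induction on $k$, \eqref{chernoff} therefore gives
\begin{equation}\label{Wk}
\nz{W_k(h)}\prec\frac{\|h\|_{L^\infty}^2}{\ep^\kappa T}+\max_{n_1,\dots,n_k}\|h\,e_{n_1}\cdots e_{n_k}\|_{L^2}^2 .
\end{equation}
With \eqref{sogge} and \eqref{ht}, we obtain
$$
\sqrt T\,\nz{W_2(1)}\prec\ep^{1+\frac\nu2-\kappa}+\ep^{\frac13-\frac\nu2},\qquad\nz{W_1(1-\iota)}\prec\ep^{2+\nu-\kappa}+\ep\rho^6 .
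$$
The same argument applies to $W'$, with $\|X_n\|^2\lesssim\rho^{2d}\|e_n\|_\infty^2$. It gives $\nz{W'}\prec\ep^{2+\nu-\kappa}+\ep\rho^{2d}$. Since $\kappa_0$ is small, and $\ell_*=\rho$ if there is a boundary, \eqref{kato} and \eqref{layer} follow.

\subsection{Proof of \eqref{long}}
A vertex defines an operator $V:L^2(\I;\cH)\to\cH^{\otimes3}$. Its restriction to the functions $\phi(s)v$, $v\in\cH$, is the vertex integrated against $\phi$. Let $V_n$ be the component of $V$ on the mode $e_n$ of an inner colour $i$. By \eqref{Wk} and \eqref{sogge},
$$
\nz{V_n^*V_n}\lesssim T\nz{W_2(e_n)}\prec\ep^{1-\kappa}+\ep^{\frac23-\nu}=:\alpha,\qquad\nz{V^*V}\lesssim T\nz{W_3(1)}\prec\ep^{-\kappa}.
$$

The integrals $\iint\phi\phi'Z$ are compressions of one operator $\mathbf Z=V'^*(\bigotimes\Op(a_i))V$, with identity factors understood in the case of a rung. The operators $\Op(a_i)$ are diagonal and do not depend on $\zeta$. Thus $\mathbf Z$ is a sum over $n$ of the form considered in \eqref{nck}. Let $\E_{in}$ be the average over all inner colours. Applying \eqref{nck} to one colour after the other, we get
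\begin{equation}\label{fluct}
\nz{\mathbf Z-\E_{in}\mathbf Z}\prec\alpha^{1/2}\max\nz{V^*V}^{1/2},
\end{equation}
the maximum being over the choice of the input colour.

In case (i) of Theorem~\ref{thB}, the right side is $O(\ep^c)$ because $\kappa$ is small. In case (ii), we first apply \eqref{fluct} to $\mathbf Z=V^*V$. The pointwise bound of Lemma~\ref{lem:melon} gives $\|\E_{in}V^*V\|\lesssim1$. Hence $\nz{V^*V}\prec1$, and the right side of \eqref{fluct} is again $O(\ep^c)$.

Finally, $\E_{in}Z$ is $O(\ep^\infty)$ for $|\ell|>\ell_*$. For $|\ell|\leq\ell_*$, inserting $\iota$ at a vertex changes the integral by $O(\ell_*W_1(1-\iota)^{1/2})$. This follows from (P1) and the Cauchy--Schwarz inequality on an outer leg of that vertex. By \eqref{layer}, this proves \eqref{long}.\qed

\section{Resonance estimates for the Laplacian}\label{sec:laplace}

We prove Lemma~\ref{lem:geometry} in the setting of Theorem~\ref{thA}. Here $T=\Lambda/\ep$, and \eqref{layer} is trivial.

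\subsection{Proof of \eqref{kato}}
Let $\rho^2\leq|\ell|\leq\ell_*$. After dilating $M_\ep$ by $1/|\ell|$, the metric is $O(c_0)$-close to the Euclidean one on bounded balls. The operator $\chi^2e^{i\ell b\Delta}$ becomes the propagator at time $\pm1$ with semiclassical parameter $1/|\ell|$. The WKB construction and stationary phase give its kernel on $M_\ep$ in the form
$$
|\ell|^{-d/2}\,e^{i\dist(x,y)^2/(4b\ell)}A_\ell(x,y).
$$
Here $A_\ell$ is supported in $\dist(x,y)\lesssim|\ell|$, and $|\partial^kA_\ell|\lesssim|\ell|^{-k}$. The error is $O(|\ell|^{-\infty})$, both pointwise and in $L^1$ of either variable.

We localise to a chart of $M$ and fix $|h|\lesssim\rho^2$. Consider the product of two such kernels, one taken at $(x,y)$ with $b=b_i$, the other at $(x+h,y+h)$ with $b=\pm b_j$. In the variables $(x,y)/|\ell|$, the mixed Hessian of its phase is close to $-\frac\ell2(b_i^{-1}\pm b_j^{-1})$ times the metric. It is nondegenerate because $|b_i|\neq|b_j|$.

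By H\"ormander's theorem \cite{Ho}, an oscillatory integral operator with frequency $|\ell|$ and nondegenerate mixed Hessian has norm $O(|\ell|^{-d/2})$ on $L^2$. We apply it on balls of radius $|\ell|$ with bounded overlap. The product kernel thus has norm $O(|\ell|^{-d/2})$, which is integrable in $\ell$. For $|\ell|\leq\rho^2$ its norm is $O(1)$, by (P1).

The $TT^*$ argument on each of the $O(1)$ time intervals now gives
$$
\int\!\!\int\big|\big(\chi U_i(s)\otimes\chi U_j(\pm s)\Psi\big)(x,x+h)\big|^2dx\,ds\lesssim\frac{\rho^2}T\|\Psi\|^2 .
$$
Taking $h=0$ yields $W_2(1)\lesssim\rho^2/T$. Integrating in $h$ yields $W'\lesssim\rho^{2d+2}/T$.

\subsection{Recollisions of geodesics}
In the rest of the paper distances are measured in the original manifold $M$.

\begin{lemma}\label{lem:recollision}
Fix $0<t_0<t_1$. For $x\in M$ and $r>0$, let $\mathcal Z_r$ be the set of $(\xi_1,\xi_2)\in(T^*_xM)^2$ such that the base points of $\Phi_1^t(x,\xi_1)$ and $\Phi_2^t(x,\xi_2)$ are within distance $r$ for some $t_0\leq|t|\leq t_1$. Then, uniformly in $x$, $\xi_4$ and $E\in\R$,
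$$
\int_{\mathcal Z_r}\delta(\Omega-E)\prod_{i=1}^4\chi(|\xi_i|)^2\,d\xi_1d\xi_2\lesssim r^{1/8},\qquad\text{where }\xi_3=-\xi_1-\xi_2-\xi_4 .
$$
The same holds after any permutation of the colours.
\end{lemma}

\begin{proof}
All the $|\xi_i|$ are of order $1$ on the support of the integrand.

\step1{The set $\mathcal Z_r$ lies in a cone of angular measure $O(r^{1/4})$.} Fix the direction of $\xi_1$. Let $\gamma_1,\gamma_2$ be the two geodesics, parametrised by arc length. An \emph{encounter} is a pair $(l_1,l_2)$, with $|l_i|$ of order $1$, such that $\dist(\gamma_1(l_1),\gamma_2(l_2))\leq r$.

Suppose that at some encounter $\dot\gamma_2$ is within $r^{1/4}$ of $\pm\dot\gamma_1$. Following $\gamma_2$ back to $x$, we find that $(x,\dot\gamma_2(0))$ is within $O(r^{1/4})$ of $(\gamma_1(l),\pm\dot\gamma_1(l))$ for some bounded $l$. The geodesic $\gamma_1$ is that close to $x$ only during $O(1)$ intervals of length $O(r^{1/4})$. So this case concerns a set of directions of $\xi_2$ of measure $O(r^{1/4})$.

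For the other directions, two encounters at distance $l$ from each other satisfy $lr^{1/4}\lesssim r+l^2$, by Taylor's formula. The encounters in a square of side $cr^{1/4}$ thus form a set of diameter $O(r^{3/4})$. There are $O(r^{-1/2})$ such squares. Hence the ratio $|b_1\xi_1|/|b_2\xi_2|=|l_1/l_2|$ lies in a set of measure $O(r^{1/4})$.

\step2{The resonant surface is transverse to most rays.} As a polynomial in $(\xi_1,\xi_2)$, write $\Omega-E=\Omega_2+\Omega_1+\Omega_0$, with $\Omega_k$ homogeneous of degree $k$. The form $\Omega_2$ is nondegenerate. The form $\Omega_1=2b_3\xi_4\cdot(\xi_1+\xi_2)$ has a gradient of order $1$. On $\{\Omega=E\}$, the derivative of $\Omega$ along the Euler vector field is $-(\Omega_1+2\Omega_0)$.

By polar coordinates and Step 1, the region $|\Omega_1+2\Omega_0|\geq y$ contributes $O(r^{1/4}/y)$. Its complement is a slab of width $O(y)$. On each hyperplane of this slab, the quadratic part of $\Omega$ has at least $2d-2\geq4$ eigenvalues of order $1$. So $\delta(\Omega-E)$ has bounded mass on bounded subsets of the hyperplane, and the slab contributes $O(y)$. We choose $y=r^{1/8}$.
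\end{proof}

\subsection{Proof of \eqref{long}}
We may assume that $\phi$ and $\phi'$ are supported in two nonadjacent intervals $J$ and $J'$ of the partition. We may also assume that the colours $1$ and $2$ are inner, and that the input of the white vertex has colour $4$. Let $V_\phi:\cH\to\cH^{\otimes3}$ be this vertex, integrated against $\phi$. Up to a transposition and identity factors,
$$
\iint\phi\phi'Z=V'^*_{\phi'}\Big(\bigotimes\Op(a_i)\Big)V_\phi .
$$
Both vertices have norm $O(1)$, by the pointwise bound of Lemma~\ref{lem:melon}.

Let $r=\ep^{c_3}$, with $c_3>0$ to be chosen small. Consider the pairs of points of $T^*M$, with frequencies in the support of $\chi$, whose trajectories under $\Phi_1$ and $\Phi_2$ have the same base point at some time in $J'$. Let $0\leq\psi\leq1$ equal $1$ within distance $r$ of this set, vanish beyond distance $2r$, and satisfy $|\partial^k\psi|\lesssim r^{-k}$. By Egorov's theorem, the states in the range of $1-\Op(\psi)$ stay away from the diagonal during $J'$. Pseudodifferential operators do not enlarge microlocal supports, so
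$$
V'^*_{\phi'}\Big(\bigotimes\Op(a_i)\Big)(1-\Op(\psi))=O(\ep^\infty).
$$
It is therefore enough to prove that $\|V_\phi^*\Op(\psi^2)V_\phi\|\lesssim\ep^c$.

By Fourier series in charts, $\psi^2$ is a sum of products $a_1\otimes a_2$ with $\sum\|a_1\|_{C^k}\|a_2\|_{C^k}\lesssim r^{-C}$. Each term gives a melon with both times in $J$, to which \eqref{melon} applies. Up to $O(r^{-C}\ep^c)$, our operator is thus the transpose of the quantisation of
$$
T\iint_{|\ell|\leq\rho}\phi(s)\overline{\phi(s')}\int_\R e^{i\ell E}g_s(E)\,dE\,ds\,ds' ,
$$
where
$$
g_s(E)=(2\pi)^{-2d}\Big(\int\delta(\Omega-E)\prod_i\chi(|\xi_i|)^2\ \psi^2\circ(\Phi_1^{-s},\Phi_2^{-s})\,d\xi_1d\xi_2\Big)\circ\Phi_4^s .
$$
By Lemma~\ref{lem:recollision}, $0\leq g_s(E)\lesssim r^{1/8}$.

We cut $J$ into intervals of length $T^{-1/2}$. We keep only the pairs $(s,s')$ in the same interval, freeze $g_s$ on each interval, and drop the condition $|\ell|\leq\rho$. By \eqref{qdecay}, the error is $O(r^{-C}(\rho T^{-1/2}+\rho^{-1}))$. By Plancherel's theorem, what remains is at most $2\pi\|\phi\|_{L^2}^2\sup g$.

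The derivatives of the symbol are bounded by powers of $1/r$. The norm of its quantisation is therefore $O(r^{1/8}+r^{-C}\ep^c)$, with $c$ and $C$ independent of $c_3$. Choosing $c_3$ small proves \eqref{long}.\qed

\end{document}
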